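# Cone and cusp singularities in big classes with Dini continuous data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the complex Monge–Ampère equation attached to a simple normal crossing divisor with coefficients in $[0,1]$ on a compact Kähler manifold. In any big class, every solution of full mass has the expected cone and cusp singularities on the ample locus, provided the data are Dini continuous. The Dini condition is optimal. The Laplacian estimate comes from a second variation argument for holomorphic discs and does not use the curvature of a model metric.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n$. Let $D=\sum_{j\in J}(1-\tau_j)Y_j$ be a divisor with simple normal crossing support, where $0\le\tau_j\le1$. Choose sections $s_j$ of hermitian line bundles defining the $Y_j$, and put
$$\mu_D=\frac{\omega^n}{\prod_j|s_j|^{2(1-\tau_j)}}.$$
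In local coordinates adapted to $D$, we set $\tau_j=1$ when $\{z_j=0\}$ is not one of the components. The local model is
$$\omega_\tau=\sum_{\tau_j=0}\frac{i\,dz_j\wedge d\bar z_j}{|z_j|^2\log^2|z_j|^2}+\sum_{\tau_j>0}\frac{i\,dz_j\wedge d\bar z_j}{|z_j|^{2(1-\tau_j)}}.$$
A positive current $T$ has *cone and cusp singularities along $D$* on an open set $U$ if each point of $U$ has a neighbourhood on which $C^{-1}\omega_\tau\le T\le C\omega_\tau$ outside $\operatorname{Supp}D$.

Let $\theta$ be a smooth closed $(1,1)$-form whose class is big. We write $\operatorname{Amp}(\theta)$ for its ample locus, which is $X$ when the class is Kähler, and $\mathcal E(X,\theta)$ for the $\theta$-psh functions of full non-pluripolar mass [BEGZ10]. With $dd^c=i\partial\bar\partial$, we consider
$$\langle(\theta+dd^c\varphi)^n\rangle=e^{f+\lambda\varphi}\mu_D,\qquad\varphi\in\mathcal E(X,\theta).\tag{MA}$$
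A function is *Dini continuous* if it has a nondecreasing modulus of continuity $m$ with $\int_0^1m(r)\,dr/r<\infty$.

**Theorem A (Main Theorem).** *Let $\tau_j\in[0,1]$ and $\lambda\in\mathbb R$, and let $f$ be Dini continuous on $X$. For every solution $\varphi$ of* (MA), *the current $\theta+dd^c\varphi$ has cone and cusp singularities along $D$ on $\operatorname{Amp}(\theta)$.*

Campana, Guenancia and Păun [CGP13] proved this for a Kähler class, smooth $f$ and $0<\tau_j\le1/2$. The case of a smooth divisor is treated in [Bre13], [JMR16] and [Yao15]. Guenancia and Păun [GP16] removed the restriction on the angles; see also Datar–Song [DS15]. Cusps go back to [Kob84] and [TY87], and the mixed case to [Gue14] and [GP16]. Kähler classes on singular pairs are covered by [GP16] and [GW16]. The Laplacian estimates in these works need bounds on second derivatives of $f$, and the classes are nef.

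Two recent developments do not address the asymptotics along $D$.

- For $D=0$ and a Kähler class, Li–Wang–Zheng [LWZ26] treated Hölder continuous $f$. Miao and Shen treated Dini continuous $f$ and showed that the condition is sharp. We rely on Seyyedali [Sey26] for the statement of their results; he also gives a second proof of the Laplacian bound.
- In big classes, Guyett–McGowan [GM26] and Trusiani [Tru26] proved smoothness on $\operatorname{Amp}(\theta)\setminus\operatorname{Supp}D$ for smooth data.

For $D\ne0$, Theorem A appears to be new already for a Kähler class with Hölder continuous $f$, and also for a general big class with smooth $f$. It applies to the Kähler–Einstein current [BG14] of any log smooth, log canonical pair with $K_X+D$ big, without a log canonical model. It thus gives the asymptotics in both settings proposed at the end of [CGP13], and in their combination.

The main step is local. Theorem 4.1 is a stronger form of the following statement.

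**Theorem B.** *Let $\tau_j\in(0,1]$. Let $u$ be a Hölder continuous psh function near $0\in\mathbb C^n$ with $(dd^cu)^n=e^f\omega_\tau^n$, where $f$ is Dini continuous. Then $dd^cu$ is quasi-isometric to $\omega_\tau$ near $0$ if and only if $u$ is strictly psh near $0$.*

The hypothesis on $f$ cannot be replaced by a weaker modulus of continuity.

**Theorem C.** *Let $n\ge2$, $\theta=\omega$, $\tau_j\in(0,1)$, $\lambda\in\mathbb R$ and $x\in\operatorname{Supp}D$. Let $m$ be continuous and nondecreasing, with $m(0)=0$ and $\int_0^1m(r)\,dr/r=\infty$. There is a function $f$, with modulus of continuity $C(m(r)+r^\alpha)$ for some $C,\alpha>0$, for which* (MA) *has a bounded solution that is smooth outside $\operatorname{Supp}D$ and does not have cone singularities near $x$.*

We now describe the proof. To a holomorphic disc $\gamma$ we attach a weighted area $I_\sigma(\gamma)$ with respect to the unknown metric. We study its least value $e_\sigma(S)$ among discs with $|\gamma_1'(0)|^2\ge S$. The second variation at an extremal disc shows that $e_\sigma(S)/S^\sigma$ is almost nonincreasing. This holds with $\sigma=1$ for all discs, and with $\sigma=\tau_1$ for discs centred on $\{z_1=0\}$. The loss at each dyadic scale is linear in the oscillation of $f$, so the Dini condition makes the losses summable. These two monotonicity properties give Theorem B (Sections 3 and 4). A maximum principle then spreads strict positivity over the ample locus (Sections 5 and 6).

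Several ingredients come from earlier work. The regularization is of the type used in [Ber19]. Extremal discs go back to Lempert [Lem81], and matrix factorization along discs is used by Coifman–Semmes [CS93]. We treat one component at a time as in [DS15], and use branched covers as in [GP16]. The comparison of consecutive regularizations in Section 5 is close to [Sey26, §3]; for related interior estimates when $D=0$, see [HS26]. The Hölder estimate near the cusps adapts [DDG+14], with the gluing of [BK07].

## 2. The regularized equations

Sections 2–5 are local. Let $B_R\subset\mathbb C^n$ be the ball of radius $R$ centred at $0$. Put $\omega_e=dd^c|z|^2$ and $\operatorname{MA}(u)=(dd^cu)^n/\omega_e^n$. We fix $\tau_j\in(0,1]$ and consider psh functions $u,\psi$ on $B_3$ with
$$\operatorname{MA}(u)=e^{f-\Psi},\qquad\Psi=\psi+\sum_j(1-\tau_j)\log|z_j|^2.\tag{1}$$
We assume that $f$ has a Dini modulus $m$ with $m(r)\ge r$, and that for some $\alpha\in(0,1)$, $p>1$ and $\Lambda\ge1$,
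$$\|u\|_{C^\alpha},\quad\sup|f|,\quad\sup\psi,\quad\|e^{-\Psi}\|_{L^p}\ \le\ \Lambda.\tag{2}$$
A constant is *uniform* if it depends only on $n,\tau,m,\alpha,p,\Lambda$.

We will use the following theorem of Kołodziej [Koł96].

**(K)** On a ball, if $0\le g\in L^q$ with $q>1$, there is a continuous psh function $\xi$ with zero boundary values such that $\operatorname{MA}(\xi)=g$ and $\sup|\xi|\le C\|g\|_{L^q}^{1/n}$.

Let $0<t\le r\le1/2$ and $\varrho=t^\ell$. Denote by $u_\varrho,\psi_\varrho,f_r$ the standard mollifications, and set
$$\Psi_\varrho=\psi_\varrho+\sum_j(1-\tau_j)\log(|z_j|^2+\varrho^2).$$
By [CKNS85] there is a strictly psh function $w=w_{t,r}\in C^\infty(\bar B_2)$ with
$$\log\operatorname{MA}(w)=\frac{w-u_\varrho}t+f_r-\Psi_\varrho,\qquad w=u_\varrho\ \text{ on }\partial B_2.\tag{3}$$

**Lemma 2.1.** *There are uniform $\ell,N\ge1$ and $t_0>0$ such that, for $t\le t_0$,*
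$$|w-u|,\ |w-u_\varrho|\le3t\,m(r)\ \text{ on }B_2,\qquad dd^cw\ge t^N\omega_e\ \text{ on }\bar B_1.$$

*Proof.* We have $\Psi_\varrho\ge\Psi$ and $\|\Psi_\varrho-\Psi\|_{L^1(B_2)}\le C\varrho$. Moreover
$$0\le e^{-\Psi}-e^{-\Psi_\varrho}\le e^{-\Psi}\min(1,\Psi_\varrho-\Psi),$$
so this difference has $L^q$ norm at most $C\varrho^{1/q-1/p}$ for a fixed $q\in(1,p)$. Let $\xi$ be given by (K) on $B_2$ for $g=e^f(e^{-\Psi}-e^{-\Psi_\varrho})$. Choose $\ell$ and $t_0$ so that $-t^2\le\xi\le0$ and $0\le u_\varrho-u\le\Lambda\varrho^\alpha\le t^2$.

The open set $\{w+\xi>u+t\,m(r)+t^2\}$ is relatively compact in $B_2$. On it, (3) gives $\operatorname{MA}(w)\ge e^{f-\Psi_\varrho}$, hence $\operatorname{MA}(w+\xi)\ge\operatorname{MA}(u)$. By the comparison principle it is empty. Likewise $\{w<u-t\,m(r)\}$ is empty, because $\operatorname{MA}(w)\le\operatorname{MA}(u)$ there. As $t\le m(r)$, the first assertion follows.

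For the second we use automorphisms of the ball, as in [BT76]. Write (3) as $\log\operatorname{MA}(w)=w/t+G$. The $C^2$ norms of $G$ and $u_\varrho$ are at most $t^{-N_1}$, with $N_1$ uniform. For a unit vector $e$, let $Y$ be the real vector field corresponding to $e-\langle z,e\rangle z/4$. It is tangent to $\partial B_2$ and its flow is holomorphic. Differentiating along this flow and using the concavity of $\log\det$, we get
$$\Delta_w(Yw)=\frac{Yw}t+YG+\operatorname{div}Y,\qquad\Delta_w(Y^2w)\ge\frac{Y^2w}t+Y(YG+\operatorname{div}Y),$$
where $\Delta_w=\operatorname{tr}_{dd^cw}dd^c$. The maximum principle bounds $|Yw|$ and $Y^2w$ from above by $Ct^{-N_1}$.

At each point of $\bar B_1$ the vectors $Y$ take every direction and have length at least $3/4$. Hence $|Dw|\le Ct^{-N_1}$ and $D^2w\le Ct^{-N_1}$ there. Since $\operatorname{MA}(w)$ has a uniform positive lower bound, the lemma follows. ∎

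We say that $u$ has **property (P)** on a ball if there are $\beta\in(0,1)$ and $s_0\in(0,1)$ such that, for every $0<s\le s_0$, some continuous function $u^s$ on that ball satisfies
$$|u^s-u|\le s,\qquad dd^cu^s\ge s^\beta\omega_e.\tag{P}$$
Constant factors in these inequalities can be absorbed by changing $\beta$ and $s_0$. A strictly psh function has property (P), with $u^s=u$.

## 3. Extremal discs

In this section we assume that $\tau_1>1/2$ and that (P) holds on $B_2$. Uniform constants may also depend on $\beta$ and $s_0$. We fix $w=w_{t,t}$ with $t$ small, and write $F=\log\operatorname{MA}(w)$ and $|V|_w^2=\sum w_{j\bar k}V^j\overline{V^k}$. No constant below depends on $t$.

### 3.1. The energy of a disc

A *disc* is a holomorphic map $\gamma=(\gamma_1,\dots,\gamma_n)$ from the unit disc $\mathbb D$ to $\bar B_1$. It has radial limits almost everywhere on the unit circle $\mathbb T$. Area $dA$ on $\mathbb D$ and length on $\mathbb T$ are normalized to have total mass one. We treat two cases together:

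- $\sigma=1$, and we put $\iota=0$;
- $\sigma=\tau_1<1$, only discs with $\gamma_1(0)=0$ are considered, and we put $\iota=1$.

Let $d\nu=\sigma|\zeta|^{2\sigma-2}dA$. This is a probability measure under which $|\zeta|^{2\sigma}$ is uniformly distributed on $[0,1]$. For $h$ continuous near $\bar B_1$, set
$$[h]=\int_{\mathbb T}h\circ\gamma-\int_{\mathbb D}h\circ\gamma\,d\nu.$$
Then $[h]\ge0$ if $h$ is psh. If $h$ is smooth and psh, Jensen's formula gives
$$[h]=\int_0^1s^{\sigma-1}\Big(\int_{|\zeta|^2<s}(h\circ\gamma)_{\zeta\bar\zeta}\,dA\Big)ds.\tag{4}$$
The *energy* of $\gamma$ is
$$I_\sigma(\gamma)=[w]=\frac1\sigma\int_{\mathbb D}(1-|\zeta|^{2\sigma})\,|\gamma'|_w^2\,dA.$$
It satisfies $I_1\le I_\sigma\le2I_1$. By Fatou's lemma it is lower semicontinuous under locally uniform convergence.

**Lemma 3.1.** *There are uniform $C$ and $a\in(0,1/8]$ such that every disc with $\gamma_1'(0)\ne0$ satisfies*
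$$[F]+\frac{1-\sigma}\sigma\le m(\operatorname{diam}\gamma(\mathbb D))+6\,m\big(I_\sigma(\gamma)^{1/2}\big)+4\iota\Big(\frac{\varrho^2}{|\gamma_1'(0)|^2}\Big)^{1/4},\tag{5}$$
*and every disc satisfies*
$$|\gamma'(0)|^2\le C\,I_1(\gamma)^{8a}.\tag{6}$$

*Proof.* We estimate the terms of (3). First, $[f_t]\le m(\operatorname{diam}\gamma(\mathbb D))$. Since $u_\varrho$ is psh,
$$[w-u_\varrho]/t\le\min\big(I_\sigma/t,\ 6m(t)\big)\le6\,m(I_\sigma^{1/2}).$$
For the last inequality, use the first entry of the minimum when $I_\sigma\le t^2$ and the second otherwise. All summands of $\Psi_\varrho$ are psh, so (5) holds for $\sigma=1$.

For $\sigma=\tau_1$ we use Dufresnoy's theorem [Hay64, Theorem 6.1]. It implies that a holomorphic function $y$ on $\mathbb D$ with $y(0)=0$ satisfies
$$\int_{|\zeta|^2<s}\frac{|y'|^2\,dA}{(1+|y|^2)^2}\ge\frac{s|y'(0)|^2}{1+s|y'(0)|^2}.$$
Take $y=\gamma_1/\varrho$ and $d=\varrho^2/|\gamma_1'(0)|^2$. From (4) and $d/(s+d)\le(d/s)^{1/4}$ we get
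$$[\log(|z_1|^2+\varrho^2)]\ge\int_0^1\frac{s^\sigma\,ds}{s+d}\ge\frac1\sigma-4d^{1/4}.$$
This proves (5).

Now let $\sigma=1$ and $I=I_1(\gamma)$. Since $[|z|^2]\ge|\gamma'(0)|^2/2$, Lemma 2.1 and (P) give
$$2I\ge t^N|\gamma'(0)|^2,\qquad 2I\ge s^\beta|\gamma'(0)|^2-8s\quad(t\le s\le s_0).$$
Put $s=I^{1/(2N)}$. If $s\le t$, the first inequality gives $|\gamma'(0)|^2\le2I^{1/2}$. If $t\le s\le s_0$, the second gives $|\gamma'(0)|^2\le10s^{1-\beta}$. If $s\ge s_0$, we use $|\gamma'(0)|\le1$. So (6) holds with $8a=(1-\beta)/(2N)$. ∎

### 3.2. The second variation

Suppose that $\gamma(\mathbb D)\Subset B_1$ and $\gamma_1'(0)\ne0$. For a bounded holomorphic map $V:\mathbb D\to\mathbb C^n$, put
$$\mathcal L(V)=\frac{\partial^2}{\partial s\,\partial\bar s}\Big|_{s=0}I_\sigma(\gamma+sV)=\int_{\mathbb T}|V|_w^2-\int_{\mathbb D}|V|_w^2\,d\nu.$$

The Wiener–Masani theorem [WM57] states that a measurable hermitian matrix function on $\mathbb T$, bounded above and below by positive constants, equals $Q^*Q$ almost everywhere, with $Q$ and $Q^{-1}$ bounded and holomorphic on $\mathbb D$. So there is a bounded holomorphic frame $V_1,\dots,V_n$, with bounded inverse, which is $w$-orthonormal almost everywhere on $\mathbb T$. After a constant unitary change, we may assume that $dz_1(V_j(0))=0$ for $j\ge2$.

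Write $\gamma'=\sum\xi_jV_j$ and set $W=\xi_1(0)\,\zeta V_1$. Then $W(0)=0$ and $dz_1(W'(0))=\gamma_1'(0)$.

**Lemma 3.2.** *Let $0\le\varepsilon\le1$. If*
$$[F]+\frac{1-\sigma}\sigma-\sum_{j\ge2}\mathcal L(V_j)\le\varepsilon,\tag{7}$$
*then $\mathcal L(W)\le\sigma^2(1+5\varepsilon)\,I_\sigma(\gamma)$.*

*Proof.* Let $h_0$ be the squared $w$-distance from $V_1$ to the span of $V_2,\dots,V_n$. Hadamard's inequality gives
$$|\det(V_1,\dots,V_n)|^2\,e^{F\circ\gamma}\le h_0\prod_{j\ge2}|V_j|_w^2.$$
The function $\log|\det(V_1,\dots,V_n)|^2$ is bounded and harmonic, with boundary values $-F\circ\gamma$. Also
$$\int\log|V_j|_w^2\,d\nu\le\int(|V_j|_w^2-1)\,d\nu=-\mathcal L(V_j).$$
Thus $\int\log h_0\,d\nu\ge-[F]+\sum_{j\ge2}\mathcal L(V_j)$. Set $h=|\zeta|^{2-2\sigma}h_0$. Since $\int\log|\zeta|^2d\nu=-1/\sigma$, assumption (7) yields
$$\int\log h\,d\nu\ge-\varepsilon.$$

Put $x=|\zeta|^{2\sigma}$ and $k=|\xi_1/\xi_1(0)|^2$. We have $|\gamma'|_w^2\ge|\xi_1|^2h_0$ and $|V_1|_w^2\ge h_0$, so
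$$A:=\frac{\sigma^2I_\sigma(\gamma)}{|\xi_1(0)|^2}\ge\int(1-x)kh\,d\nu,\qquad B:=\frac{\mathcal L(W)}{|\xi_1(0)|^2}\le1-\int xh\,d\nu.$$
The means of $\log k$ over circles centred at $0$ are nonnegative, and $x+(1-x)k\ge k^{1-x}$. Jensen's inequality therefore gives
$$A+1-B\ge\int k^{1-x}h\,d\nu\ge e^{-\varepsilon}.$$
As $\int\log(1-x)\,d\nu=-1$, it also gives $A\ge e^{-1-\varepsilon}$. Hence
$$B\le A+1-e^{-\varepsilon}\le\big(1+e(e^\varepsilon-1)\big)A\le(1+5\varepsilon)A.\qquad∎$$

### 3.3. From one scale to the next

Define
$$e_\sigma(y,S)=\inf\{I_\sigma(\gamma):\ \gamma(0)=y,\ |\gamma_1'(0)|^2\ge S\}.$$
Write $H(x,R)=\{y:\ y_1=x_1,\ |y-x|\le R\}$. When $\iota=1$, it is understood that $x_1=0$.

**Lemma 3.3.** *There is a uniform $E_0>0$ with the following property. Let $|x|\le1/2$, $0<E\le E_0$ and $S>0$, and assume that*
$$\varepsilon:=(n+7)\big(m(E^a)+\iota\,(\varrho^2/S)^{1/6}\big)\le1/14.$$
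*If $e_\sigma(\cdot,S)\ge E$ on $H(x,E^a)$, then $e_\sigma(x,S/2)\ge2^{-\sigma}(1-7\varepsilon)E$.*

*Proof.* Put $q=\sigma(1+3\varepsilon)$ and $P(\gamma)=E\,(|\gamma_1'(0)|^2/S)^q$. Consider
$$\mathcal J(\gamma)=I_\sigma(\gamma)+E^{1-2a}|\gamma(0)-x|^2-E^{1-4a}|\gamma'(0)|^2-P(\gamma)$$
on the set $\mathcal K$ of discs satisfying
$$\gamma_1(0)=x_1,\qquad|\gamma(0)-x|\le E^a,\qquad|\gamma_1'(0)|^2\le S,\qquad I_\sigma(\gamma)\le E.$$

It suffices to show that $\mathcal J\ge-2\varepsilon E$ on $\mathcal K$. Indeed, take a disc centred at $x$ with $|\gamma_1'(0)|^2\ge S/2$. If it is not in $\mathcal K$, its energy is at least $E$. If it is in $\mathcal K$, its energy is then at least $(2^{-q}-2\varepsilon)E\ge2^{-\sigma}(1-7\varepsilon)E$.

By Montel's theorem and lower semicontinuity, $\mathcal J$ attains its minimum at some $\gamma\in\mathcal K$. Suppose that $\mathcal J(\gamma)<-2\varepsilon E$. For $E_0$ small, (6) gives $E^{1-4a}|\gamma'(0)|^2\le CE^{1+4a}\le\varepsilon E$. Hence
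$$I_\sigma(\gamma)+E^{1-2a}|\gamma(0)-x|^2+\varepsilon E<P(\gamma)\le E.\tag{8}$$
In particular $I_\sigma(\gamma)<E$ and $|\gamma(0)-x|<E^a$. The hypothesis then gives $|\gamma_1'(0)|^2<S$. So the three inequalities defining $\mathcal K$ are strict at $\gamma$. From (8) and $q\ge1/2$ we also get $|\gamma_1'(0)|^2\ge\varepsilon^2S$.

*Step 1: the disc is small.* Fix $\zeta_0\in\mathbb D$ and put $d=1-|\zeta_0|$. Let
$$b(\zeta)=\frac{1+\bar\zeta_0\zeta}{1-\bar\zeta_0\zeta},\qquad g_s(\zeta)=\zeta e^{-sb(\zeta)}.$$
For small $s>0$, the map $g_s$ sends $\mathbb D$ injectively into itself, and $g_s'(0)=e^{-s}$. Let $G_s$ be $|g_s^{-1}|^{2\sigma}$ on $g_s(\mathbb D)$ and $1$ elsewhere. Then $G_s\ge|\zeta|^{2\sigma}$ and
$$I_\sigma(\gamma)-I_\sigma(\gamma\circ g_s)=\frac1\sigma\int(G_s-|\zeta|^{2\sigma})\,|\gamma'|_w^2\,dA.$$
Thus $\gamma\circ g_s\in\mathcal K$. By minimality, the left side is at most $2s(\varepsilon+q)E\le6sE$. Divide by $s$ and apply Fatou's lemma:
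$$\int|\zeta|^{2\sigma}\,(\operatorname{Re}b)\,|\gamma'|_w^2\,dA\le3E.$$

On $\{|\zeta-\zeta_0|<d/2\}$ we have $\operatorname{Re}b\ge1/(Cd)$. So the integral of $|\gamma'|_w^2$ over this set is at most $CEd$ when $|\zeta_0|\ge1/2$. When $|\zeta_0|\le1/2$, the same bound follows from $I_\sigma(\gamma)\le E$. Applying (6) to $\zeta\mapsto\gamma(\zeta_0+\tfrac d2\zeta)$ gives
$$|\gamma'(\zeta_0)|\le CE^{4a}(1-|\zeta_0|)^{4a-1}.$$
Therefore $\operatorname{diam}\gamma(\mathbb D)\le CE^{4a}\le E^a$, and $\gamma(\mathbb D)\Subset B_1$.

*Step 2: the contradiction.* If $V$ is bounded and holomorphic with $dz_1(V(0))=0$, then $\gamma+sV\in\mathcal K$ for small $s\in\mathbb C$. Minimality gives
$$\mathcal L(V)+E^{1-2a}|V(0)|^2\ge E^{1-4a}|V'(0)|^2+q^2P(\gamma)\,\frac{|dz_1(V'(0))|^2}{|\gamma_1'(0)|^2}.\tag{9}$$
Take $V=\zeta V_j$. Since $\mathcal L(\zeta V_j)\le1$, we get $|V_j(0)|^2\le E^{4a-1}$. Now take $V=V_j$ with $j\ge2$, to obtain $-\mathcal L(V_j)\le E^{2a}$. By (5), the left side of (7) is at most
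$$7m(E^a)+nE^{2a}+4\iota\Big(\frac{\varrho^2}{\varepsilon^2S}\Big)^{1/4}\le\varepsilon.$$
Finally, take $V=W$ in (9). Lemma 3.2 and (8) give
$$q^2P(\gamma)\le\mathcal L(W)\le\sigma^2(1+5\varepsilon)I_\sigma(\gamma)<q^2P(\gamma),$$
a contradiction. ∎

**Proposition 3.4.** *There are uniform $E_0,C_1,C_2>0$ such that the following holds. Let $|x|\le1/4$ and $0<E\le E_0$, and assume that $e_\sigma(\cdot,S)\ge E$ on $H(x,C_1E^a)$. Then*
$$e_\sigma(x,S')\ge\tfrac14E\,(S'/S)^\sigma\qquad\text{whenever }S'>0\text{ and }\iota C_2\varrho^2\le S'\le S.$$
*If $\sigma=1$, then moreover $dd^cw\ge\dfrac E{2S}\,i\,dz_1\wedge d\bar z_1$ at $x$.*

*Proof.* Let $C_1=\sum_{j\ge0}2^{-ja/2}$ and assume $C_1E_0^a\le1/4$. Applying Lemma 3.3 repeatedly, we get
$$e_\sigma(\cdot,2^{-k}S)\ge E^{(k)}\quad\text{on }H\Big(x,\,E^a\sum_{j\ge k}2^{-ja/2}\Big),$$
where $E^{(0)}=E$ and $E^{(k+1)}=2^{-\sigma}(1-7\varepsilon_k)E^{(k)}$. We stop at the first $k$ with $2^{-k}S\le S'$. As $E^{(j)}\le2^{-j/2}E$,
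$$\sum_{j<k}\varepsilon_j\le(n+7)\sum_{j\ge0}m(2^{-ja/2}E_0^a)+C\,C_2^{-1/6}.$$
By the Dini condition this is at most $1/14$ for $E_0$ small and $C_2$ large. So each application is legitimate, and $E^{(k)}\ge2^{-k\sigma}E/2$. This proves the first assertion.

For the second, apply the first to the discs $\zeta\mapsto x+s\zeta V$, with $V\in\mathbb C^n$. Their energy is $\frac12s^2|V|_w^2+o(s^2)$ as $s\to0$. ∎

## 4. The local Laplacian estimate

**Theorem 4.1.** *Assume* (1), (2), *and property* (P) *on $B_R$. Then $dd^cu\ge c\,\omega_\tau$ on a ball $B_{R'}$. If $\psi\ge-\Lambda$, then also $dd^cu\le C\omega_\tau$ there. The positive constants $c,C,R'$ depend only on the uniform data and on $\beta,s_0,R$.*

Theorem B follows by taking $\psi=0$ and $u^s=u$; its "only if" part is immediate.

*Proof.* The upper bound follows from the lower one. Indeed, $dd^cu\ge c\,\omega_\tau$ implies
$$c^{n-1}dd^cu\wedge\omega_\tau^{n-1}\le(dd^cu)^n\le C\omega_\tau^n$$
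off the coordinate hyperplanes, and $dd^cu$ has no mass on them.

*Step 1: reduction to $\tau_j>1/2$.* Choose integers $k_j$ with $k_j\tau_j\in(1/2,1]$. Let $k=\max k_j$ and $\pi(z)=(z_j^{k_j})_j$. Near $0$, the function $u\circ\pi$ satisfies (1) and (2) with angles $k_j\tau_j$ and new uniform data.

It also has property (P). To see this, fix $b\in C_c^\infty(\mathbb C)$ equal to $|z|^2$ on $\bar{\mathbb D}$, and define $\delta$ by $\delta^{2k}=s^{1-\beta}$. For a small fixed $c>0$, the function
$$u^s\circ\pi+c\,s\sum_jb(z_j/\delta)$$
is within $2s$ of $u\circ\pi$. Its Levi form is at least $c\,s\,\delta^{-2}\omega_e=c\,s^{1-(1-\beta)/k}\omega_e$.

The conclusion for $u\circ\pi$ implies that for $u$. After a dilation we are therefore in the setting of Section 3, for each of the coordinates. Write $\tau=\tau_1$. It is enough to prove that
$$dd^cu\ge c\,|z_1|^{2\tau-2}\,i\,dz_1\wedge d\bar z_1\quad\text{on }B_{1/8}.\tag{10}$$

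*Step 2: discs centred on the divisor.* Every disc has $|\gamma'(0)|\le1$, so $e_\sigma(\cdot,2)=+\infty$. Apply Proposition 3.4 with $S=2$ and $E=E_0$. If $\tau=1$, we get (10) by letting $t\to0$. If $\tau<1$, we get a uniform $c_1>0$ with
$$e_\tau(x,S)\ge c_1S^\tau\qquad(x_1=0,\ |x|\le1/4,\ S\ge C_2\varrho^2).\tag{11}$$

*Step 3: discs centred near the divisor.* Put $\delta_k=2^{-k}$ and $R_k=(1+\delta_k^a)/8$. We will choose $K$ large and $c_*$ small. We claim that, whenever $\delta_k\ge\varrho$,
$$e_1(x,K^2\delta_k^2)\ge c_*\delta_k^{2\tau}\qquad\text{for }|x_1|\le\delta_k,\ |x|\le R_k.\tag{12}$$
For $k=0$ the left side is infinite. Assume (12) for all indices $j<k$, and write $\delta=\delta_k$ and $R=(R_{k-1}+R_k)/2$.

Given $x\in B_R$, let $j<k$ be the largest index with $|x_1|\le\delta_j$. Then $\delta_j\le2\max(|x_1|,\delta)$. For $c_*$ small we have $C_1(c_*\delta_j^{2\tau})^a\le(R_j-R_{j+1})/2\le R_j-R$. So Proposition 3.4 applies with $\sigma=1$ and yields
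$$dd^cw\ge\frac{c_*}{4K^2}\,(|z_1|^2+\delta^2)^{\tau-1}\,i\,dz_1\wedge d\bar z_1\quad\text{on }B_R.\tag{13}$$

Suppose that a disc $\gamma$ violates (12) at the index $k$. By (6), applied to subdiscs, $|\gamma'|\le C(c_*\delta)^{4a}$ on $\{|\zeta|\le1/2\}$. For $c_*$ small, $\gamma$ therefore maps this set into $B_R$. By (13), the function $y=\gamma_1/\delta$ satisfies
$$|y(0)|\le1,\qquad|y'(0)|\ge K,\qquad\int_{|\zeta|<1/2}(1+|y|^2)^{\tau-1}|y'|^2\,dA\le6K^2.$$
In the next two paragraphs, $C$ denotes absolute constants.

By the Cauchy–Schwarz inequality, $(1+|y|^2)^{\tau/2}$ has oscillation at most $CK$ on some circle $\{|\zeta|=r\}$ with $1/4<r<1/2$. Let $M$ be the minimum of $|y|$ on this circle. If $M>1$, then $y$ takes every value of modulus less than $M$ inside the circle, by the argument principle. This forces $(1+M^2)^\tau-1\le6K^2$. In either case, $|y|\le CK^{1/\tau}$ on $\{|\zeta|\le1/4\}$.

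Thus $|y''|\le CK^{1/\tau}$ on $\{|\zeta|\le1/8\}$. Since $1/\tau<2$, for $K$ large we have on $\{|\zeta|=2/K\}$
$$|y-y'(0)\zeta|\le1+CK^{1/\tau-2}<2\le|y'(0)\zeta|.$$
By Rouché's theorem, $y$ has a zero $\zeta_0$ with $|\zeta_0|<2/K$. At this zero, $|y'(\zeta_0)|\ge K-CK^{1/\tau-1}\ge K/2$.

The disc $\hat\gamma(\zeta)=\gamma(\zeta_0+\zeta/2)$ is centred on $\{z_1=0\}\cap B_{1/4}$, and $|\hat\gamma_1'(0)|\ge K\delta/4$. If $K^2\ge16\max(1,C_2)$, then (11) gives
$$c_1\delta^{2\tau}\le I_\tau(\hat\gamma)\le4I_1(\gamma)<4c_*\delta^{2\tau}.$$
This is impossible for $c_*\le c_1/4$, and (12) is proved.

For each fixed $k\ge1$, inequality (13) now holds on $B_{1/8}$ for all small $t$. Let $t\to0$ and then $k\to\infty$ to obtain (10). ∎

## 5. Propagation of positivity

**Proposition 5.1.** *Assume* (1) *and* (2). *Let $v$ satisfy $\|v\|_{C^\alpha}\le\Lambda$ and $dd^cv\ge2\Lambda^{-1}\omega_e$ on $B_3$, and put $\eta=v-u$. There is a uniform $\vartheta>0$ with the following property. If $c_0>0$ and*
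$$dd^cu\ge c_0\,\omega_e\quad\text{on }\{\eta>\eta(0)+\vartheta\},$$
*then $dd^cu\ge c\,\omega_e$ near $0$, where $c>0$ depends only on $c_0$ and the uniform data.*

Note that $\vartheta$ does not depend on $c_0$.

*Proof.* Add a constant to $v$ so that $\eta(0)=0$, and take $\vartheta=1/(16N\Lambda)$. Choose a smooth function $b\ge0$ on $\bar B_1$, supported in $\{\eta\ge2\vartheta\}$, with $b\ge\eta$ on $\{\eta\ge3\vartheta\}$. Its $C^2$ norm can be taken uniformly bounded. Set
$$\tilde\eta=\eta-b-3\vartheta-\Lambda^{-1}|z|^2.$$
Then $\tilde\eta\le-\Lambda^{-1}|z|^2$ on $\bar B_1$, and $\tilde\eta\ge-4\vartheta$ on a ball $B_R$ of uniform radius.

Define $L$ by $\frac14\log L=\log(n+2)+4$, and fix $r$ with $3(L+1)m(r)\le1$. For large $k$, put
$$t_k=L^{-k},\qquad w_k=w_{t_k,r},\qquad T_k=\operatorname{tr}_{dd^cw_k}\omega_e,\qquad A_k=N\Lambda\log(1/t_k).$$
From now on, constants and the meaning of "large $k$" may depend on $c_0$. With $\varrho=t_k^\ell$, let
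$$\eta_k=v_\varrho-b-3\vartheta-\Lambda^{-1}|z|^2+C_0u_\varrho-(1+C_0)w_k.$$
For large $k$ we have $dd^cu_\varrho\ge c_0\omega_e$ on the support of $b$. So for a suitable $C_0$,
$$\Delta_{w_k}\eta_k\ge\Lambda^{-1}T_k-n(1+C_0),\qquad|\eta_k-\tilde\eta|\le Ct_k.$$

As $r$ is fixed, (3) gives $\operatorname{Ric}(dd^cw_k)\ge-t_k^{-1}dd^cw_k-C\omega_e$. The Chern–Lu inequality [Lu68], with flat target, then reads
$$\Delta_{w_k}\log T_k\ge-t_k^{-1}-CT_k.$$
Consider
$$Q=\log T_k+A_k\eta_k+\frac{w_{k-1}-w_k}{t_k}.$$
Since $A_k\to\infty$ and $A_kt_k\to0$, for large $k$ we have
$$t_k\,\Delta_{w_k}Q\ge\operatorname{tr}_{dd^cw_k}dd^cw_{k-1}-n-2,\qquad|Q-\log T_k-A_k\tilde\eta|\le2.$$

Let $M_k=\max_{\bar B_1}(\log T_k+A_k\tilde\eta)$, and consider a maximum point of $Q$ on $\bar B_1$.

- If it lies on $\partial B_1$, then $T_k\le nt_k^{-N}$ and $\tilde\eta\le-\Lambda^{-1}$ there. So $M_k\le\log n+4$.
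- If it is interior, then $dd^cw_{k-1}\le(n+2)\,dd^cw_k$ there, so $T_k\le(n+2)T_{k-1}$. Since $A_k\tilde\eta\le A_{k-1}\tilde\eta$, we get $M_k\le M_{k-1}+\log(n+2)+4$.

The first value of $M_k$ is bounded by Lemma 2.1. By induction, $M_k\le C+\frac14\log(1/t_k)$. On $B_R$ we have $-A_k\tilde\eta\le\frac14\log(1/t_k)$, and hence
$$dd^cw_k\ge C^{-1}t_k^{1/2}\omega_e,\qquad|w_k-u|\le t_k.$$
So (P) holds on $B_R$ with $\beta=3/4$, and Theorem 4.1 applies. ∎

## 6. From $C^0$ to Laplacian estimates: proof of the Main Theorem

### 6.1. Reference metrics and charts

Write $U=\operatorname{Amp}(\theta)$ and $M=X\setminus\bigcup_{\tau_j=0}Y_j$. If $M\ne X$, then $\lambda>0$, because the right side of (MA) has finite mass. In that case we multiply $\theta$ and $\varphi$ by $\lambda$ and assume that $\lambda=1$.

By [Bou04, Theorem 3.17] there is $\chi_0\le0$, smooth on $U$ and tending to $-\infty$ along $X\setminus U$, such that $\theta+dd^c\chi_0$ is a Kähler current. Rescaling $\omega$ or the hermitian metrics only adds a constant to $f$. We may therefore assume that $\theta+dd^c(s\chi_0)\ge\omega$ for $1\le s\le1+\varepsilon_0$, and that the $|s_j|$ are small. Put
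$$\varphi_P=-\sum_{\tau_j=0}\log\log^2|s_j|^2,\qquad\varphi_c=\sum_{\tau_j>0}|s_j|^{2\tau_j},$$
$$\omega_P=\omega+dd^c\varphi_P,\qquad\omega_o=\omega_P+dd^c\varphi_c,\qquad\theta_P=\theta+dd^c\varphi_P,\qquad\phi=\varphi-\varphi_P.$$
The following facts are standard; see [Gue14]. The metric $\omega_P$ is complete on $M$, and $\omega_o$ has cone and cusp singularities along $D$. We have $\omega_o\ge\omega_P/2\ge\omega/4$, and $\omega_o^n$ is comparable to $e^{\varphi_P}\mu_D$. Finally, $\varphi_P\in\mathcal E(X,k\omega)$ for $k\ge1$.

We use quasi-coordinates [Kob84], [TY87]. Cover $X$ by finitely many adapted charts, numbered so that $\tau_j=0$ exactly for $j\le d$. For $x\in M$ and a small fixed $r_0$, define $\pi_x:B_4\to M$ by
$$\pi_x(z)_j=x_j\,|x_j|^{-r_0z_j}\quad(j\le d),\qquad\pi_x(z)_j=x_j+r_0z_j\quad(j>d).$$
These maps are local biholomorphisms with $\pi_x(0)=x$. Direct computation gives the following, uniformly in $x$:

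- $C^{-1}\omega_e\le\pi_x^*\omega_P\le C\omega_e$;
- $\pi_x^*\theta_P=dd^ch_x$, with $h_x$ bounded in $C^1$;
- $\pi_x^*(e^{\varphi_P}\mu_D)=e^{g_x-\psi_x}\omega_e^n$, with $g_x$ bounded in $C^1$ and $\psi_x=\sum_{j>d}(1-\tau_j)\log|x_j+r_0z_j|^2$.

The functions $\psi_x$ are bounded above, and the $e^{-\psi_x}$ are bounded in $L^p$ for some $p>1$. The psh function $u_x=h_x+\phi\circ\pi_x$ satisfies, wherever it is locally bounded,
$$\operatorname{MA}(u_x)=\exp\big((f+\lambda\phi)\circ\pi_x+g_x-\psi_x\big).\tag{14}$$

### 6.2. $C^0$ and Hölder estimates

**Proposition 6.1.** *We have $\chi_0-C\le\phi\le C$ on $M$. For every compact set $Z\subset U$, the function $\phi$ is uniformly Hölder continuous on $Z\cap M$ for the distance of $\omega_P$.*

*Proof.* Suppose first that $M=X$. The density in (MA) then lies in $L^p$ for some $p>1$. When $\lambda<0$, this uses the openness theorem [Bern15]: if $\psi$ is psh and $e^{-\psi}$ is integrable near a point, so is $e^{-p\psi}$ for some $p>1$. A solution with $L^p$ density has minimal singularities [BEGZ10, Theorem B] and is locally Hölder continuous on $U$ [DDG+14, Theorem D]. This settles the case $M=X$, so assume now that $M\ne X$ and $\lambda=1$.

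*Step 1: $C^0$ estimates.* By [BEGZ10, Corollary 2.3], if $\varphi_1,\varphi_2$ are potentials in a big class and $\varphi_2$ has full mass, then the Monge–Ampère mass of $\varphi_1$ on $\{\varphi_2<\varphi_1\}$ is at most that of $\varphi_2$. Consequently a subsolution $\varphi_1$ of (MA) lies below any supersolution $\varphi_2$ of full mass with $\int e^{\varphi_2}\mu_D<\infty$.

Choose $k\ge1$ with $k\omega\ge\theta$. For the form $k\omega$, the function $\varphi$ is a subsolution and $\varphi_P+C$ is a supersolution. Thus $\phi\le C$. Using $\varphi$ as the supersolution for $\theta$, we also obtain:

> $(*)$ If $\Phi$ is quasi-psh and bounded above on $M$, and $\theta_P+dd^c\Phi\ge c\,\omega_o$ for some $c>0$, then $\Phi\le\phi+C'$ for some $C'$.

Indeed, $\Phi+\varphi_P-C'$ extends to a subsolution when $C'$ is large. Taking $\Phi=\chi_0+\varphi_c$ gives $\phi\ge\chi_0-C$.

Put $\chi=(1+\varepsilon_0)\chi_0+\varphi_c-C$. For $C$ large,
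$$\theta_P+dd^c\chi\ge\omega_o,\qquad\chi\le0,\qquad\chi\le\phi+\varepsilon_0\chi_0.\tag{15}$$
The same choice gives (15) when $M=X$.

*Step 2: Kiselman transforms.* Let $\delta>0$ be small and $c=\delta^\beta$, where $\beta\in(0,1/4)$ will be fixed below. Write $B_P$ for balls of $\omega_P$. For $y\in M$ and $z\in B_2$, define
$$K(y)=\inf_{0<t\le\delta}\Big(\sup_{B_P(y,t)}\phi+c\log\frac\delta t\Big),\qquad K_x(z)=\inf_{0<t\le\delta}\Big(\sup_{B(z,t)}u_x+c\log\frac\delta t\Big).$$
The function $K_x$ is psh by Kiselman's minimum principle [Kis78]. The inclusions
$$B_P(\pi_x(z),t/C)\subset\pi_x(B(z,t))\subset B_P(\pi_x(z),Ct)$$
show that $K_x-h_x$ and $K\circ\pi_x$ differ by at most $C_0c$, with $C_0$ independent of $x$ and $\delta$.

Let $\varepsilon=C_3c$, and set
$$\Phi=(1-\varepsilon)K+\varepsilon\chi,\qquad v_x=(1-\varepsilon)K_x+\varepsilon(h_x+\chi\circ\pi_x)-32C_0c|z|^2.$$
For $C_3$ large we have $dd^cv_x\ge c\,\pi_x^*\omega_o$. Moreover,
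$$v_x-h_x\quad\text{and}\quad\Phi\circ\pi_x-32C_0c|z|^2\quad\text{differ by at most }C_0c.\tag{16}$$

Let $\tilde\Phi(y)$ be the supremum of $(v_x-h_x)(z)$ over all $x\in M$ and $z\in B_1$ with $\pi_x(z)=y$. By (16), $\tilde\Phi$ is within $C_0c$ of $\Phi$, and only points with $|z|\le1/2$ matter in the supremum. Over a sufficiently small coordinate ball of $M$, each such point lies on a holomorphic section of $\pi_x$ with values in $B_1$, by path lifting.

So $\tilde\Phi$ is locally a supremum of functions $\Phi'$ with $\theta_P+dd^c\Phi'\ge c\,\omega_o$. Its upper semicontinuous regularization satisfies the hypothesis of $(*)$. It follows that
$$\Gamma:=\sup_{U\cap M}(\Phi-\phi)<\infty.$$

*Step 3: we show that $\Gamma\le7C_0c$.* Suppose not, and choose $x\in U\cap M$ with $(\Phi-\phi)(x)\ge\Gamma-C_0c$. Take $\kappa>0$ so small that $\kappa|\chi(x)|\le C_0c$ and $v=v_x+\kappa\,\chi\circ\pi_x$ is strictly psh. Then $(v-u_x)(0)\ge\Gamma-3C_0c$.

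By (16), and because $\chi\to-\infty$ along $X\setminus U$, the set
$$O=\{z\in B_1\cap\pi_x^{-1}(U):\ v-u_x>\Gamma-4C_0c\}$$
is relatively compact in $B_1\cap\pi_x^{-1}(U)$. Put $\hat u(z)=\sup_{B(z,\delta)}u_x$. Since $\Phi-\phi\le K-\phi$, on $O$ we have
$$\hat u-u_x\ge K_x-u_x\ge\Gamma-6C_0c\ge C_0c.$$

The psh function $e^{u_x}$ is uniformly bounded. Its supremum over $B(z,\delta)$ therefore exceeds its mean over $B(z,\sqrt\delta)$ by at most $C\sqrt\delta$. Integrating in $z$ gives $\int_{B_1}(e^{\hat u}-e^{u_x})\le C\sqrt\delta$, whence
$$\int_Oe^{u_x}\le C\sqrt\delta/c\le C\delta^{1/4}.$$
Fix $q\in(1,p)$. By (14) and Hölder's inequality, $\|\mathbf 1_O\operatorname{MA}(u_x)\|_{L^q}\le C\delta^{(1/q-1/p)/4}$. Let $\xi$ be the corresponding solution given by (K) on $B_1$. We fix $\beta<(1/q-1/p)/(4n)$, so that $|\xi|<C_0c$ for small $\delta$.

Put $v'=v+\xi-\Gamma+4C_0c$. Then $\{u_x<v'\}\subset O$, and $\operatorname{MA}(v')\ge\operatorname{MA}(u_x)+\operatorname{MA}(v)$ on $O$. Since $v$ is strictly psh, the comparison principle shows that $\{u_x<v'\}$ has measure zero, so it is empty. But it contains $0$, a contradiction.

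*Step 4: conclusion.* On $Z\cap M$ the function $\phi-\chi$ is bounded, so Step 3 gives $K-\phi<C_Zc$ there. Hence for each $y\in Z\cap M$ there is $t\le\delta$ with
$$\Big(\sup_{B_P(y,t)}\phi-\phi(y)\Big)+c\log\frac\delta t\le C_Zc.$$
Both terms on the left are nonnegative, so $t\ge e^{-C_Z}\delta$. Thus $\phi\le\phi(y)+C_Z\delta^\beta$ on $B_P(y,e^{-C_Z}\delta)$ for all small $\delta$, which is the Hölder estimate. ∎

### 6.3. Laplacian estimates

Let $T=\theta+dd^c\varphi$, and put $\eta=\chi-\phi$ on $U\cap M$. By (15), $\eta\le\varepsilon_0\chi_0\le0$. So for each $k>0$, the set $\{\eta>-k\}$ lies in a compact subset of $U$.

Fix $k$. By Proposition 6.1 and (14), after a fixed dilation the functions $u_x$ with $\eta(x)>-k$ satisfy (1) and (2) with data independent of $x$. Here we take all angles equal to $1$ and $\psi=\psi_x$. After enlarging $\Lambda$, the functions $v=h_x+\chi\circ\pi_x$ satisfy the hypotheses of Proposition 5.1, and $v-u_x=\eta\circ\pi_x$.

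We obtain $\vartheta>0$, depending on $k$, with the following property. If $T$ dominates a positive multiple of $\omega_P$ on $\{\eta>s\}$, then it does so on $\{\eta>\max(s-\vartheta,-k)\}$. The hypothesis is vacuous for $s=0$. After finitely many steps we get $T\ge c_k\omega_P$ on $\{\eta>-k\}$. As $\eta$ is bounded on $Z\cap M$ for every compact $Z\subset U$,
$$T\ge c_Z\,\omega_P\quad\text{on }Z\cap M.$$

Now fix $x_0\in U$ and adapted coordinates centred at $x_0$. Consider the charts $\pi_x$ for the points $x\in M$ near $x_0$ with $x_j=0$ for all $j>d$. After a dilation, (14) is equation (1) with $\psi=0$, with angles $1$ for $j\le d$ and $\tau_j$ for $j>d$. The data are independent of $x$, and the $u_x$ are uniformly strictly psh.

Theorem 4.1 gives $C^{-1}\pi_x^*\omega_\tau\le\pi_x^*T\le C\pi_x^*\omega_\tau$ on a ball of fixed radius. The images of these balls cover the intersection of $M$ with a neighbourhood of $x_0$. This proves Theorem A. ∎

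## 7. Optimality of the Dini condition

We prove Theorem C. Take adapted coordinates on a small ball $B$ centred at $x$.

We first construct a cone metric in $[\omega]$ which equals $c\,dd^c\sum_j|z_j|^{2\tau_j}$ near $x$. Replace a local potential of $\omega$ having a strict minimum at $x$ by its regularized maximum with a constant. This gives a smooth form $\omega'\ge0$ in $[\omega]$, which vanishes near $x$ and equals $\omega$ outside $B$. Choose the hermitian metrics so that, on $B$, $|s_j|=|z_j|$ for the components through $x$ and $|s_j|$ is constant for the others. Let $g$ be a smooth function on $X$ equal to $\sum_{\tau_j=1}|z_j|^2$ on $B$. For small $c>0$,
$$\omega'+c\,dd^c\Big(g+\sum_{j\in J}|s_j|^{2\tau_j}\Big)$$
is the required metric. Its density with respect to $\mu_D$ is positive and is a polynomial in the $|s_j|^{2\tau_j}$ and $|s_j|^{2-2\tau_j}$ with smooth coefficients. In particular it is Hölder continuous.

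Let $\tau_*=\min\tau_j$ and $\mu(s)=m(e^{-2s/\tau_*})$. Then $\mu$ decreases to $0$ and $\int^\infty\mu=\infty$. For large $s_0$, let $h'$ be the convolution of $\mu\mathbf 1_{[s_0,\infty)}$ with a smooth probability density supported in $[-1,0]$. Let $h$ be its primitive equal to $1$ for $s\le s_0-1$, and put $b=\sqrt h$. Then $b\to\infty$, and
$$|b^{(i)}|+|(1/b)^{(i)}|\le C\mu/b\qquad(i=1,2,3).$$

In the local coordinates $\zeta_j=z_j^{\tau_j}$, with $s=-\log|\zeta|^2$, define
$$u=b(s)|\zeta_1|^2+b(s)^{-1}|\zeta_2|^2+\sum_{j\ge3}|\zeta_j|^2.$$
Its complex Hessian in $\zeta$ is $\operatorname{diag}(b,b^{-1},1,\dots,1)(\mathrm{Id}+R)$, where $|R|\le C\mu(s)$ and $|\nabla R|\le C\mu(s)/|\zeta|$. For $s_0$ large, $u$ is psh and equals $|\zeta|^2$ outside a tiny neighbourhood of $x$. We may thus replace the local potential $c|\zeta|^2$ by $cu$. The new metric is smooth outside $\operatorname{Supp}D$. It is not quasi-isometric to $\omega_\tau$ near $x$, since $b\to\infty$.

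The logarithm of the density has changed by $f_1=\log\det(\mathrm{Id}+R)$, which depends only on $(|\zeta_1|,\dots,|\zeta_n|)$. Take two such vectors at small distance $d$. If both have length at most $2\sqrt d$, the values of $f_1$ differ by at most $C\,m((4d)^{2/\tau_*})$. Otherwise the gradient bound shows that they differ by at most $C\sqrt d$.

For points of $X$ at small distance $r$ we have $4d\le r^{\tau_*/2}$. So $f_1$ has modulus of continuity $C(m(r)+r^{\tau_*/4})$. This proves Theorem C for $\lambda=0$. The potential $\varphi$ just constructed is Hölder continuous, so for general $\lambda$ it suffices to replace $f$ by $f-\lambda\varphi$. ∎

## 8. Further comments

Proposition 6.1 uses only the boundedness of $f$, and Sections 2–5 allow a psh weight. Theorem A therefore remains true when $f$ is replaced by $f-\psi$, with $\psi$ bounded and quasi-psh. This contains the statement on cone singularities in [CGP13, Theorem B].

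We have not considered negative coefficients, that is, $\tau_j>1$. In that range the quasi-isometry class of $\omega_\tau$ depends on the coordinates when $n\ge2$, and the weight $\Psi$ in (1) is no longer psh. Our estimates also say nothing about the rate at which the constants degenerate near $X\setminus\operatorname{Amp}(\theta)$.
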